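# Stability of the Adams spectral sequence under $Sq^0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at every prime, each line of each finite page of the Adams spectral sequence for the sphere stabilizes under $Sq^0$, together with its differentials. On the $E_2$-page this proves a conjecture of Hưng, and shows that each line has bounded dimension and is generated by finitely many $Sq^0$-families. The limiting differentials compute the stable cohomotopy of the classifying stack of one perfect group scheme. This turns the Uniform Doomsday Conjecture, with finite sums allowed as targets, into a Segal conjecture for that group. We deduce Minami's New Doomsday Conjecture for all families outside an explicit subspace, which has at most half the dimension in each internal degree.

## 1. Introduction

Fix a prime $p$. Let $k=\mathbb F_p$, let $A$ be the Steenrod algebra, and write $\mathrm{Ext}^{s,t}=\mathrm{Ext}_A^{s,t}(k,k)$. Let $E_r^{s,t}$ denote the Adams spectral sequence of the sphere, with $d_r:E_r^{s,t}\to E_r^{s+r,t+r-1}$.

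The $p$-th power map of $A_*$ induces a ring endomorphism $\theta:\mathrm{Ext}^{s,t}\to \mathrm{Ext}^{s,pt}$, called $Sq^0$ or $P^0$. A *family* is a sequence of nonzero classes of positive filtration with $x_{j+1}=\theta x_j$. The Hopf classes $h_j$ and the Kervaire classes $h_j^2$ are examples.

Minami's New Doomsday Conjecture [Mi] says that only finitely many members of a family survive. The Uniform Doomsday Conjecture of Burklund and Xu [BX] predicts more: for large $j$, one has $d_r(x_j)=\gamma\, y_j\ne0$ for a fixed $r$, a fixed class $\gamma$ and a family $y_j$.

Our starting point is the work of Meier, Shi and Zeng [MSZ]. They matched the slice differentials behind the Kervaire invariant theorem with Tate differentials governed by the Segal conjecture for $C_2$. We establish a relation between Adams differentials and the Segal conjecture for all families at once.

### Previous results

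At $p=2$, Minami's conjecture holds in filtration 1 by Adams [Ad] and in filtration 2 by Hill, Hopkins and Ravenel [HHR]. The last Kervaire class was settled in [LWX]. The odd-primary Kervaire families are treated in [R1] for $p\ge5$ and in the preprint [O] for $p=3$.

In higher filtration, results have been obtained one family at a time. Bruner's formulas [BMMS] give families of differentials whose targets must then be shown to be nonzero. Burklund and Xu [BX] proved $d_4(h_j^3)=h_0^3g_{j-2}\neq0$ for $j\ge6$, which does not follow from those formulas.

The $E_2$-page at $p=2$ has been computed through filtration 5 [Li, Ch]. Davis [D] proved that any fixed nonzero class has nonzero product with $h_j$ for large $j$. Hưng conjectured that $Sq^0$ is eventually an isomorphism on each line, and proved the analogue for the source of the Singer transfer [Hu]. Carlisle and Wood [CW] proved boundedness of dimensions for the related hit problem. Palmieri [Pa] asked whether $\theta^{-1}\mathrm{Ext}$ is finite-dimensional in each bidegree.

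### New results

Let $G$ be the group scheme of power series $z+a_1z^p+a_2z^{p^2}+\cdots$ under composition. Its coordinate ring is the sub-Hopf algebra
$$\mathcal O(G)=k[\xi_1,\xi_2,\dots]\subset A_*,\qquad |\xi_i|=2(p^i-1).$$
For $p=2$, our $\xi_i$ are the squares of Milnor's generators.

Let $C^\bullet=\mathcal O(G)^{\otimes\bullet}$ be the cosimplicial cobar construction. Let $\bar C^\bullet$ be its perfection, obtained by adjoining all $p$-power roots. It is graded by $\mathbb D=2\mathbb Z[1/p]$. Since $p$-th powers in $A_*$ lie in $\mathcal O(G)$,
$$H^s_t:=H^s(\bar C^\bullet)_t=\operatorname*{colim}_j \mathrm{Ext}^{s,tp^j}.$$
A class $x\in H^s_t$ therefore has representatives $x_j\in\mathrm{Ext}^{s,tp^j}$ for large $j$. Every family arises in this way from a nonzero $x$ with $t>0$.

We say that a statement holds for *sufficiently sparse* $\mathbf j=(j_1,\dots,j_m)$ if it holds whenever $j_1,\ j_2-j_1,\dots,j_m-j_{m-1}$ are all large enough. For $\mathbf t=(t_1,\dots,t_m)\in\mathbb D^m$, put
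$$E_2^{s,a}(\mathbf t)=\big(H^*_{t_1}\otimes\dots\otimes H^*_{t_m}\otimes \mathrm{Ext}^{*,a}\big)^s,$$
where the superscript is total cohomological degree. Multiplication gives a map
$$\mu_{\mathbf j}:E_2^{s,a}(\mathbf t)\longrightarrow \mathrm{Ext}^{s,\;a+\sum t_ip^{j_i}},\qquad x^{(1)}\otimes\dots\otimes x^{(m)}\otimes\gamma\longmapsto x^{(1)}_{j_1}\cdots x^{(m)}_{j_m}\gamma .$$

**Theorem A.** *Given $\mathbf t,s,a$, the map $\mu_{\mathbf j}$ is an isomorphism for sufficiently sparse $\mathbf j$. Moreover, for each $s$:*

1. *There is a $c$ such that $\theta:\mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s,pt}$ is an isomorphism whenever $2p^c\mid t$.*
2. *The dimension of $\mathrm{Ext}^{s,t}$ is bounded independently of $t$. So is the base-$p$ digit sum of any $t$ with $\mathrm{Ext}^{s,t}\ne0$.*
3. *The line $\mathrm{Ext}^{s,*}$ is spanned by products of $\theta$-iterates of finitely many classes.*

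Part 1 proves Hưng's conjecture and answers Palmieri's question. By part 2, the $p$-completed stable $n$-stem modulo Adams filtration $s$ has order bounded independently of $n$.

**Theorem B.** *The groups $E_2(\mathbf t)$ form the second page of a spectral sequence with differentials $d_r:E_r^{s,a}(\mathbf t)\to E_r^{s+r,a+r-1}(\mathbf t)$. Given $\mathbf t,r,s,a$, for sufficiently sparse $\mathbf j$ the map $\mu_{\mathbf j}$ induces an isomorphism*
$$E_r^{s,a}(\mathbf t)\cong E_r^{s,\;a+\sum t_ip^{j_i}}$$
*commuting with $d_r$.*

*In particular, given $r$ and $s$, there is a $c$ such that $\dim E_r^{s,t}$ is unchanged when a run of at least $c$ zeros in the base-$p$ expansion of $t$ is lengthened.*

Let $W$ denote Witt vectors and $\mathbb W$ spherical Witt vectors. We regard $\operatorname{Tot}\mathbb W(\bar C^\bullet)$ as the stable cohomotopy spectrum of $BG_{\rm perf}$. Call $x\in H^s_t$ *cospherical* if it lies in the image of
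$$\pi_{-s}\operatorname{Tot}\mathbb W(\bar C^\bullet)\longrightarrow H^s(\bar C^\bullet).$$

**Theorem C.** *Let $0\ne x\in H^s_t$ with $t>0$. For large $j$, the class $x_j$ is not hit by a differential. Furthermore:*

1. *If $x$ is not cospherical, there are an integer $r$ and finitely many classes $y^{(i)}\in H^*_t$ and $\gamma_i\in\mathrm{Ext}^{*,r-1}$ such that, for all large $j$,*
$$d_r(x_j)=\sum_i y^{(i)}_j\gamma_i\neq0\quad\text{in }E_r .$$
2. *If $x$ is cospherical, then for each $r$ the class $x_j$ survives to $E_r$ for all large $j$.*

Thus the Uniform Doomsday Conjecture, with a finite sum allowed in place of a single product, is equivalent to the absence of nonzero cospherical classes of positive degree. For a finite group in place of $G$, this absence follows from the Segal conjecture [Ca].

Let $Z^s_t\subset H^s_t$ be the subspace of classes that lift to $H^s(W(\bar C^\bullet))$.

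**Theorem D.** *Let $t>0$.*

1. *For every $s$, we have $\dim H^s_t=\dim Z^s_t+\dim Z^{s+1}_t$. Hence $\sum_{i\le s}\dim Z^i_t\le\frac12\sum_{i\le s}\dim H^i_t$.*
2. *A cospherical class in $H^s_t$ lies in $Z^s_t$, and is annihilated by every algebraic Steenrod operation that raises $s$.*

*Consequently, Minami's conjecture holds, in the uniform form of Theorem C(1), for every family outside $Z^s_t$ and for every family on which such an operation is nonzero in $H^*$. If $H^{s-1}_t=0$, it holds for every family in $H^s_t$.*

For example, take $p=2$ and $t=3$. The relation $h_jh_{j+1}=0$ gives $H^2_3=0$, so $h_j^3$ supports a differential for large $j$. This recovers Mahowald's conjecture, first proved in [BX], with no further calculation. The same argument applies to every family of lowest filtration in its internal degree, at every prime.

**What is not proved.** The two doomsday conjectures remain open in full. The Kervaire families lie in $Z^2$. For them, Theorem C says that the lengths of the differentials either become constant or tend to infinity, and we do not decide which. Our constants are not explicit.

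**Method.** Theorem A follows from descent along Frobenius kernels and the noetherian property of unstable modules. It is in the spirit of the generic cohomology of [CPSK]. For Theorem B we pass to a reduced product over all $j$, a device related to the ultraproducts of [BSS]. There, $z\mapsto(z^{p^j})_j$ is a homomorphism out of a perfect ring, so it lifts uniquely to spherical Witt vectors.

## 2. The $E_2$-page

### 2.1. Small modules

Let $\mathcal P$ be the dual of $\mathcal O(G)$, graded by *weight*, which is half the degree. This is the algebra of reduced powers; for $p=2$ it is a copy of $A$. Modules are $\mathbb Z$-graded. We write $k(w)$ for the trivial module in weight $w$, and $N(w)=N\otimes k(w)$ for a shift of $N$.

A module is *unstable* if $P^iy=0$ whenever $i$ exceeds the weight $|y|$. We use two standard facts.

- **(U1)** Submodules and tensor products of finitely generated unstable modules are finitely generated [S, §§1.8, 4.6].
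- **(U2)** In an unstable module, the Milnor basis element $P(r_1,r_2,\dots)$ annihilates $y$ if $\sum r_i>|y|$.

For (U2), it suffices to consider $z_1\cdots z_n\in k[z_1,\dots,z_n]$, which generates a free unstable module. Its coaction has polynomial degree at most $n$ in the $\xi_i$.

Call a module *small* if it has a finite filtration whose quotients are shifts of finitely generated unstable modules. By (U1), small modules are closed under subquotients, extensions and tensor products.

Let $\mathcal P_n$ be the span of the $P(r_1,r_2,\dots)$ with all $r_i<p^n$. This normal sub-Hopf algebra is dual to the coordinate ring of the $n$-th Frobenius kernel of $G$. The algebra $\mathcal P$ is free over it, and $\mathcal P/\!/\mathcal P_n$ is $\mathcal P$ with weights multiplied by $p^n$. Also,
$$\mathcal P_1=k[q_1,q_2,\dots]/(q_i^p),$$
where $q_i$ is the primitive dual to $\xi_i$.

The Frobenius twist $\Phi M$ is $M$ with weights multiplied by $p$ and with $\mathcal P$ acting through $\mathcal P/\!/\mathcal P_1$. The exact functor $\Phi$ has a left adjoint $T_0$. Its derived functors are given by
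$$(T_qN)_w=\operatorname{Tor}_q^{\mathcal P_1}(k,N)_{pw}.$$

**Lemma 2.1.** *If $N$ is small, then so is $T_qN$.*

*Proof.* We first show that $\operatorname{Tor}_q^{\mathcal P_1}(k,k)$ is a small $\mathcal P$-module. Let $F\subset k[z]$ be the span of the $z^{p^i}$ for $i\ge0$, with $|z|=1$. There is an exact sequence
$$0\to\Phi F\to F\to k(1)\to0.$$
Since $q_iz=z^{p^i}$, its connecting homomorphism gives an isomorphism
$$V:=\operatorname{Tor}_1^{\mathcal P_1}(k,k)\cong(\Phi F)(-1).$$
Thus $V$ and $\Phi V$ are small.

The cohomology of $\mathcal P_1$ is $S(V^\vee)$ for $p=2$. For odd $p$ it is $\Lambda(V^\vee)\otimes S(\Phi V^\vee)$, with $\Phi V^\vee$ in degree 2. These descriptions are natural for automorphisms over any base ring. They are therefore equivariant for conjugation, which induces the $\mathcal P$-action [J, I.4.27, I.6.7]. Dually, $\operatorname{Tor}_q^{\mathcal P_1}(k,k)$ embeds in a finite sum of modules $V^{\otimes a}\otimes(\Phi V)^{\otimes b}$, so it is small.

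Next we show that $\operatorname{Tor}_q^{\mathcal P_1}(k,N)$ is small. By long exact sequences, we may assume that $N$ is a shift of a finitely generated unstable module. Let $I$ be the augmentation ideal of $\mathcal P_1$. The ideal $I^d$ is spanned by Milnor basis elements with $\sum r_i\ge d$. By (U2), it annihilates the generators of $N$ for large $d$. Normality gives $I\mathcal P=\mathcal PI$, so the $I^dN$ form a finite filtration by submodules. We may therefore assume that $\mathcal P_1$ acts trivially on $N$. In that case
$$\operatorname{Tor}_q^{\mathcal P_1}(k,N)\cong\operatorname{Tor}_q^{\mathcal P_1}(k,k)\otimes N,$$
which is small.

Finally, $\Phi T_qN$ is a summand of $\operatorname{Tor}_q^{\mathcal P_1}(k,N)$. So it suffices to see that $M$ is small whenever $\Phi M$ is. Every subquotient of $\Phi M$ has the form $\Phi M'$. Upward shifts preserve instability, so the shifts in the definition of smallness can be taken divisible by $p$. And $\Phi M'$ is finitely generated and unstable exactly when $M'$ is. ∎

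Call a complex $N$ of $\mathcal P$-modules *small* if its homology modules are small, vanish in sufficiently negative degrees, and have a common lower bound on their weights. By Lemma 2.1, the total derived functor $\mathbf T$ of $T_0$ preserves small complexes. If the weights of $H_*N$ are at least $w_0$, then those of $H_*\mathbf TN$ are at least $w_0/p$.

Put
$$e^s_w(N)=\operatorname{Hom}_{D(\mathcal P)}(N,k(w)[s]).$$
For small $N$ this is finite-dimensional. We have an adjunction isomorphism and a hyperext spectral sequence:
$$e^s_{pw}(N)\cong e^s_w(\mathbf TN),\qquad e^i_w(H_qN)\Longrightarrow e^{i+q}_w(N).\tag{1}$$
Below, "for highly divisible $w$" means for all $w\in p^c\mathbb Z$, where $c$ may depend on the other data.

**Lemma 2.2.** *Let $N$ be a small complex whose homology lies in positive weights. For each $s$, we have $e^s_w(N)=0$ for highly divisible $w$.*

*Proof.* By (1) we may assume that $N$ is a module. We induct on $s$, the case $s<0$ being trivial.

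The modules $T_qN$ are small and lie in positive weights. By induction, $e_w^{s-q}(T_qN)=0$ for all $q\ge1$ and highly divisible $w$. Hence $e^s_w(T_0N)\to e^s_{pw}(N)$ is onto for such $w$. Iterating, for each fixed $n$ the map
$$e^s_w(T_0^nN)\longrightarrow e^s_{p^nw}(N)$$
is onto for highly divisible $w$.

By (U2), there is a finite set of homogeneous elements that generates $N$ over $\mathcal P_n$ for all large $n$. Choose $n$ so large that their weights also lie strictly between $0$ and $p^n$. Then $k\otimes_{\mathcal P_n}N$ vanishes in all weights divisible by $p^n$. This says that $T_0^nN=0$. ∎

**Proposition 2.3.** *Fix $s$ and a small complex $N$. For highly divisible $w$, the following maps are isomorphisms:*

- *(a) the Frobenius twist $e^s_w(k)\to e^s_{pw}(k)$;*
- *(b) the composition product $\bigoplus_i e^i_w(k)\otimes e_0^{s-i}(N)\to e^s_w(N)$.*

*Proof.* Under (1), the map in (a) is induced by the counit $\mathbf Tk\to k$. The fibre of the counit has homology $T_qk$ for $q\ge1$, which lies in positive weights. Lemma 2.2 proves (a).

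The map in (b) is induced by the evaluation map
$$N\longrightarrow\bigoplus_i e^i_0(N)^\vee\otimes k[i].$$
Its fibre $N'$ is small. Since $e^*_0(k)=k$, we have $e^*_0(N')=0$.

For large $n$, the homology of $N''=\mathbf T^nN'$ lies in nonnegative weights. By (1), $e^*_0(N'')=0$. A module $M$ in nonnegative weights satisfies $e^0_0(M)=M_0^\vee$ and $e_0^i(M)=0$ for $i>0$. The spectral sequence (1) therefore shows that the homology of $N''$ vanishes in weight $0$.

Lemma 2.2 now gives $e^i_{p^nw}(N')=e^i_w(N'')=0$ for $i\le s$ and highly divisible $w$. This proves (b). ∎

**Corollary 2.4.** *Given $s$ and $a$, there is a $c$ such that, for all $b\in2p^c\mathbb Z$, the maps*
$$H^i(C^\bullet)_b\to\mathrm{Ext}^{i,b}\to H^i_b\quad(i\le s),\qquad \bigoplus_i\mathrm{Ext}^{i,b}\otimes\mathrm{Ext}^{s-i,a}\to\mathrm{Ext}^{s,a+b}$$
*are isomorphisms.*

*Proof.* Let $E\subset A$ be the exterior algebra on the Milnor primitives $Q_i$, so that $A/\!/E=\mathcal P$.

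The generator $y\in H^1(BC_p;k)$ satisfies $Q_iy=z^{p^i}$, where $z=\beta y$. As in Lemma 2.1, a connecting homomorphism identifies $\operatorname{Tor}^E_1(k,k)$ with a shift of $F$. The cohomology of $E$ is generated in degree one, so $\operatorname{Tor}^E_q(k,k)$ embeds in a shift of $F^{\otimes q}$.

Let $N$ be the summand of $k\otimes^{\mathbf L}_Ek$ in internal degrees congruent to $a$ modulo 2. Regrade it so that degree $a+2w$ has weight $w$. Then $N$ is a small complex. Change of rings gives $e^*_w(N)=\mathrm{Ext}^{*,a+2w}$, compatibly with multiplication by $e^*_w(k)=H^*(C^\bullet)_{2w}$.

Proposition 2.3(b) for $a=0$ gives the first isomorphism. Part (a) then gives the second. Part (b) for general $a$ gives the third. ∎

### 2.2. Proof of Theorem A

Part 1 follows from Corollary 2.4. In particular, every $H^s_t$ is finite.

We prove the statement about $\mu_{\mathbf j}$ by induction on $m$, the case $m=0$ being trivial. Put $b=\sum t_ip^{j_i}$. For large $j_1$, Corollary 2.4 identifies $\mathrm{Ext}^{s,a+b}$ with $(H^*_b\otimes\mathrm{Ext}^{*,a})^s$. It remains to show that $\bigotimes_iH^*_{t_i}\to H^*_b$ is an isomorphism in degrees at most $s$.

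Fix $e$ so that $a'=t_1p^e$ lies in $2p^c\mathbb Z$. Since $\theta$ is a ring automorphism of $H^*(\bar C^\bullet)$, we may replace $b$ by
$$p^{e-j_1}b=a'+\sum_{i\ge2}t_ip^{\,j_i-j_1+e}.$$
In this internal degree, and in internal degree $a'$, the groups $H^i$ and $\mathrm{Ext}^i$ agree for $i\le s$. The assertion is thus the case $m-1$, with $a'$ in place of $a$.

The remaining parts use the following lemma.

**Lemma 2.5.** *Suppose that $\mathrm{Ext}^{s,t(n)}\neq0$ for all $n$. After passing to a subsequence,*
$$t(n)=a+\sum_{i=1}^mt_ip^{j_i(n)},$$
*where $m\ge0$, $a\ge0$ and the positive even integers $t_i$ are fixed, and where $j_1(n)$ and all $j_{i+1}(n)-j_i(n)$ tend to infinity.*

*Proof.* The generators of the May spectral sequence have positive filtration and internal degrees of the form $2p^i-2p^j$ or $2p^i-1$ [R2, §3.2]. Hence
$$t(n)=2\sum_{\nu=1}^q\pm p^{e_\nu}-l,\qquad q\le2s,\quad 0\le l\le s,\quad 0\le e_1\le\dots\le e_q.$$
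Pass to a subsequence on which $q$, $l$ and the signs are constant, and on which each of $e_1,\ e_2-e_1,\dots$ is constant or tends to infinity.

Collect $-l$ and the terms with constant exponent into $a$. Group the remaining terms whose exponents have constant differences, and discard the groups with sum zero. This gives the stated form with all $t_i\neq0$. For large $n$ the map $\mu_{\mathbf j(n)}$ is an isomorphism onto a nonzero group, so $a\ge0$ and $t_i>0$. ∎

Along such a subsequence, both $\dim\mathrm{Ext}^{s,t(n)}$ and the digit sum of $t(n)$ are eventually constant. This proves part 2.

If the $t(n)$ are distinct, then $m\ge1$. When $m=1$ and $a=0$, the group $\mathrm{Ext}^{s,t(n)}$ eventually lies in the image of $\theta$. Otherwise it is eventually spanned by products of classes of filtration less than $s$. So one of these two descriptions applies to $\mathrm{Ext}^{s,t}$ for all but finitely many $t$. Induction on $s$, and then on $t$, proves part 3. ∎

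## 3. The differentials

We identify abelian groups and discrete rings with their Eilenberg–Mac Lane spectra. The spectral sequence of a cosimplicial spectrum $Y^\bullet$ is that of its Tot tower, with $E_2^{s,a}=H^s(\pi_aY^\bullet)$.

We use the following theorem of Lurie [Lu, Example 5.2.7], in the form given in [BSY, §2.1].

**Spherical Witt vectors.** *To each perfect $k$-algebra $R$ there is functorially associated a connective, $p$-complete $\mathbb E_\infty$-ring $\mathbb W(R)$ with $\pi_0\mathbb W(R)=W(R)$ and $k\otimes\mathbb W(R)\simeq R$. For every $p$-complete $\mathbb E_\infty$-ring $S$, there is a natural equivalence*
$$\operatorname{Map}_{\mathbb E_\infty}(\mathbb W(R),S)\simeq\operatorname{Hom}_{\rm Ring}(R,\pi_0S/p).\tag{2}$$

### 3.1. A periodic Adams resolution

Let $K=k^{tS^1}$. This is an $\mathbb E_\infty$-algebra over $k$ with $\pi_*K=k[u^{\pm1}]$ and $|u|=2$. Put $K^\bullet=K^{\otimes(\bullet+1)}$, with tensor products taken over the sphere. As a cosimplicial graded ring,
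$$\pi_*K^\bullet=A_*^{\otimes\bullet}\otimes U^\bullet,\qquad U^n=k[u_0^{\pm1},\dots,u_n^{\pm1}].$$
Here $U^\bullet$ is the Amitsur complex of $k\to k[u^{\pm1}]$, so its cohomology is $k$. Thus $k^{\otimes(\bullet+1)}\to K^\bullet$ is an isomorphism on $E_2$. The spectral sequence of $K^\bullet$ is therefore the Adams spectral sequence.

Let $\bar B^\bullet$ be the perfection of the subring $C^\bullet\otimes U^\bullet\subset\pi_*K^\bullet$. It is graded by $\mathbb D$, and $H^*(\bar B^\bullet_t)=H^*_t$. The rings $\bar B_0^n$ are perfect. The cosimplicial $\bar B^\bullet_0$-module $\bar B^\bullet_t$ is levelwise free on $u_0^{t/2}$, and is classified by the cocycle $(u_1/u_0)^{t/2}$.

### 3.2. Line bundles

A *line bundle* over a cosimplicial $\mathbb E_\infty$-ring $R^\bullet$ is a cosimplicial module that is levelwise free of rank one and whose structure maps carry generators to generators. Equivalence classes of line bundles form the group
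$$\operatorname{Lin}(R^\bullet)=\pi_0\operatorname{Tot}\Sigma\, gl_1R^\bullet.$$
Taking $\pi_0$ gives a homomorphism $\operatorname{Lin}(R^\bullet)\to H^1((\pi_0R^\bullet)^\times)$.

For a perfect ring $R$, the map $gl_1\mathbb W(R)\to R^\times$ has a natural section. Indeed, its fibre has homotopy groups $1+pW(R)$ and $\pi_i\mathbb W(R)$ for $i>0$, so the fibre is $p$-complete. The group $R^\times$ is uniquely $p$-divisible. The section is the composite
$$R^\times\simeq \operatorname{map}(\mathbb S[1/p],gl_1\mathbb W(R))\longrightarrow gl_1\mathbb W(R).$$

Apply this section to the cocycle $(u_1/u_0)^{t/2}$. We obtain a line bundle $L_t^\bullet$ over $\mathbb W(\bar B_0^\bullet)$, and we fix an identification
$$k\otimes L_t^\bullet=\pi_0L^\bullet_t/p\cong\bar B^\bullet_t.$$
By construction, $t\mapsto[L_t^\bullet]$ is a homomorphism.

### 3.3. Lifting large powers of Frobenius

For a sequence of spectra or abelian groups, put
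$$\textstyle\prod'_jY_j=\operatorname*{colim}_{n}\prod_{j\ge n}Y_j.$$
This functor is exact, is lax symmetric monoidal, and commutes with homotopy groups. It therefore commutes with the finite stages of Tot towers, and with every finite page of their spectral sequences.

**Proposition 3.1.** *For each $t\in\mathbb D$ there is a map of cosimplicial spectra*
$$\lambda_t:L_t^\bullet\longrightarrow M_t^\bullet:=\textstyle\prod'_j\Sigma^{-tp^j}K^\bullet$$
*whose effect on $\pi_0$ is reduction to $\bar B_t^\bullet$ followed by $\psi(z)=(z^{p^j})_j$.*

*Proof.* The formula for $\psi$ makes sense because $z^{p^j}$ lies in $\pi_*K^\bullet$ for large $j$. The map $\psi$ is additive, multiplicative and cosimplicial.

Put $R^\bullet=M_0^\bullet$. This is a cosimplicial $\mathbb E_\infty$-ring whose homotopy groups are killed by $p$, so it is levelwise $p$-complete. By the adjunction (2), the map $\psi:\bar B_0^\bullet\to\pi_0R^\bullet$ lifts to a map of cosimplicial $\mathbb E_\infty$-rings
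$$\mathbb W(\bar B_0^\bullet)\longrightarrow R^\bullet.$$
Let $L_{t,R}^\bullet$ be the base change of $L_t^\bullet$ along this map.

The module $M_t^\bullet$ is also a line bundle over $R^\bullet$, with levelwise generator $(u_0^{tp^j/2})_j$. Multiplication gives equivalences $M^\bullet_t\otimes_{R^\bullet}M^\bullet_{t'}\simeq M^\bullet_{t+t'}$. Moreover, $\psi$ induces an isomorphism
$$\pi_0L^\bullet_{t,R}=\bar B_t^\bullet\otimes_{\bar B_0^\bullet}\pi_0R^\bullet\;\cong\;\pi_0M_t^\bullet.\tag{3}$$
Hence $\delta(t)=[M_t^\bullet]-[L^\bullet_{t,R}]$ defines a homomorphism
$$\delta:\mathbb D\longrightarrow\ker\big(\operatorname{Lin}(R^\bullet)\to H^1((\pi_0R^\bullet)^\times)\big).$$

We claim that $\delta=0$. Let $Y=\operatorname{Tot}\Sigma\,\tau_{\ge1}gl_1R^\bullet$. It is a limit of spectra whose homotopy groups are killed by $p$, so it is $p$-complete. There is an exact sequence
$$H^0(\pi_0R^\bullet)^\times\to\pi_0Y\to\operatorname{Lin}(R^\bullet)\to H^1((\pi_0R^\bullet)^\times).$$
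The first group is $\prod'_jk^\times$, which is killed by $p-1$. The first map is therefore zero, and the target of $\delta$ is $\pi_0Y$. Since $Y$ is $p$-complete and $\mathbb D\cong\mathbb Z[1/p]$, we have $\operatorname{Hom}(\mathbb D,\pi_0Y)=0$. This proves the claim.

Choose an equivalence $L^\bullet_{t,R}\simeq M^\bullet_t$. On $\pi_0$ it differs from (3) by an element of $H^0(\pi_0R^\bullet)^\times=\prod'_jk^\times$. Multiplying each factor of $M_t^\bullet$ by a suitable integer removes this difference. The composite $L_t^\bullet\to L_{t,R}^\bullet\simeq M_t^\bullet$ is the required map. ∎

### 3.4. Proof of Theorem B

Define $E_r(\mathbf t)$ to be the spectral sequence of the levelwise tensor product
$$Y^\bullet=L^\bullet_{t_1}\otimes\dots\otimes L^\bullet_{t_m}\otimes K^\bullet .$$
Each $K^n$ is a sum of shifts of $k$. Therefore the external product gives an isomorphism
$$\pi_*Y^\bullet\cong\bar B^\bullet_{t_1}\otimes_k\dots\otimes_k\bar B^\bullet_{t_m}\otimes_k\pi_*K^\bullet.$$
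By the Eilenberg–Zilber theorem, the $E_2$-page is the one defined in the introduction. It is finite in each bidegree, by Theorem A.

Let $\mathbf j(n)$ be any sequence for which $j_1(n)$ and all $j_{i+1}(n)-j_i(n)$ tend to infinity. It suffices to prove the isomorphism statement for large $n$ along every such sequence.

Reindex $\lambda_{t_i}$ along $n\mapsto j_i(n)$. Multiply the resulting maps together with the diagonal $K^\bullet\to\prod'_nK^\bullet$. This gives a cosimplicial map
$$Y^\bullet\longrightarrow\textstyle\prod'_n\Sigma^{-b(n)}K^\bullet,\qquad b(n)=\sum_i t_ip^{j_i(n)},$$
and hence a map of spectral sequences
$$E_r^{s,a}(\mathbf t)\longrightarrow\textstyle\prod'_nE_r^{s,a+b(n)}.\tag{4}$$
On homotopy groups, the cosimplicial map sends $z_1\otimes\dots\otimes z_m\otimes y$ to $\big(z_1^{p^{j_1(n)}}\cdots z_m^{p^{j_m(n)}}y\big)_n$. So on $E_2$ the map (4) is $(\mu_{\mathbf j(n)})_n$.

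We show by induction on $r$ that, in each fixed bidegree, $\mu_{\mathbf j(n)}$ induces an isomorphism on $E_r$ for large $n$. The case $r=2$ is Theorem A.

Assume the statement for $r$. By (4), each element $y\in E_r^{s,a}(\mathbf t)$ satisfies $d_r\mu_{\mathbf j(n)}y=\mu_{\mathbf j(n)}d_ry$ for large $n$. The group is finite, so one bound on $n$ works for all $y$. Apply this to the differentials entering and leaving a given bidegree. Taking homology gives the statement for $r+1$.

Finally, suppose that the assertion about runs of zeros fails. Then there are pairs $t(n),t'(n)$, differing by one zero in a run of length at least $n$, such that $\dim E_r^{s,t(n)}\ne\dim E_r^{s,t'(n)}$. Interchanging them if necessary, we may assume $\mathrm{Ext}^{s,t(n)}\ne0$. Apply Lemma 2.5.

For large $n$, the expansion of $t(n)$ consists of those of $a,t_1,\dots,t_m$, separated by zeros. The altered run must be one of these separating runs. Hence $t'(n)=a+\sum t_ip^{j_i'(n)}$, where $\mathbf j'(n)$ also becomes arbitrarily sparse. Both dimensions eventually equal $\dim E_r^{s,a}(\mathbf t)$, a contradiction. ∎

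## 4. Cospherical classes

**Proposition 4.1.** *A class $x\in H^s_t$ is cospherical if and only if $x\otimes1\in E_2^{s,0}(t)$ is a permanent cycle.*

*Proof.* Setting all $u_i=1$ gives a map of cosimplicial rings $\bar B_0^\bullet\to\bar C^\bullet$, which trivializes the cocycle defining $L_t^\bullet$. Base change therefore gives a map $L_t^\bullet\to\mathbb W(\bar C^\bullet)$.

After rescaling by an integer prime to $p$, its reduction $\bar B_t^\bullet\to\bar C^\bullet$ is again given by $u_i\mapsto1$. On cohomology this is the inclusion of the summand $H^*_t$. It follows that the spectral sequence of $\mathbb W(\bar C^\bullet)\otimes K^\bullet$ is $\bigoplus_tE_r(t)$.

Suppose that $x$ is the image of $\alpha\in\pi_{-s}\operatorname{Tot}\mathbb W(\bar C^\bullet)$. The spectra $\mathbb W(\bar C^n)$ are connective, so $\alpha$ has Tot filtration at least $s$. It determines a permanent cycle in $H^s(W(\bar C^\bullet))$ that reduces to $x$. Mapping to $\mathbb W(\bar C^\bullet)\otimes K^\bullet$ shows that $x\otimes1$ is a permanent cycle.

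Conversely, suppose that $x\otimes1$ is a permanent cycle. The spectral sequence $E_r(t)$ converges conditionally and is finite in each bidegree, so it converges strongly [Bd, Theorem 7.1]. Thus $x\otimes 1$ is represented by an element of $\pi_{-s}\operatorname{Tot}(L_t^\bullet\otimes K^\bullet)$.

For a connective $p$-complete spectrum $X$, the maps
$$X\to\operatorname{Tot}(X\otimes k^{\otimes(\bullet+1)})\to\operatorname{Tot}(X\otimes K^\bullet)$$
are equivalences. The first is Bousfield's convergence theorem [Bo, Theorem 6.6], and the second is an isomorphism on $E_2$. Apply this to each $L_t^n$. Computing the Tot of the diagonal as an iterated Tot, we obtain
$$\operatorname{Tot}L_t^\bullet\simeq\operatorname{Tot}(L_t^\bullet\otimes K^\bullet).$$

Our element therefore comes from $\pi_{-s}\operatorname{Tot}L_t^\bullet$. Since $E_2^{*,a}(t)=0$ for $a<0$, no differential enters $E_r^{s,0}(t)$. So the reduction of this element in $H^s_t$ is exactly $x$. Its image in $\pi_{-s}\operatorname{Tot}\mathbb W(\bar C^\bullet)$ shows that $x$ is cospherical. ∎

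**Proof of Theorem C.** As just noted, $x\otimes1$ is not a boundary. Only differentials of length at most $s$ can hit $x_j$. Theorem B therefore shows that $x_j$ is not hit for large $j$.

If $x$ is not cospherical, then by Proposition 4.1 the class $x\otimes1$ supports a nonzero $d_r$. Represent its target by
$$\sum_iy^{(i)}\otimes\gamma_i\in E_2^{s+r,r-1}(t).$$
Theorem B gives part 1. If $x$ is cospherical, then $x\otimes 1$ is a permanent cycle, and Theorem B gives part 2. ∎

## 5. Proof of Theorem D

### 5.1. Finiteness of Witt vector cohomology

For a $\mathbb D$-graded commutative $k$-algebra $R$, let $W_\ell(R)_t$ consist of the Witt vectors $(a_0,\dots,a_{\ell-1})$ with $a_i\in R_{p^it}$. The Witt addition polynomials are isobaric, so this is a subgroup. Its Verschiebung filtration has quotients $R_{p^it}$ for $0\le i<\ell$. It follows that $W_\ell(R)=\bigoplus_tW_\ell(R)_t$.

Put $W(R)_t=\lim_\ell W_\ell(R)_t$, a natural summand of $W(R)$. If $R$ is perfect, then $W(R)_t$ is $p$-complete and torsion-free, and its reduction modulo $p^\ell$ is $W_\ell(R)_t$.

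**Proposition 5.1.** *For $t>0$, the groups $\mathbb H^s_t=H^s(W(\bar C^\bullet)_t)$ are finite.*

*Proof.* We have $\mathbb H^0_t=0$, so assume $s\ge1$. The group $\mathbb H^s_t$ is derived $p$-complete, and $\mathbb H^s_t/p$ embeds in the finite group $H^s_t$. Hence $\mathbb H^s_t$ is a finitely generated $\mathbb Z_p$-module.

The quotient $\mathbb H^s_t/p^\ell$ embeds in $H^s(W_\ell(\bar C^\bullet)_t)$. We will show that the latter group is killed by $p^{O(\log\ell)}$. For large $\ell$, this excludes a free summand of $\mathbb H^s_t$.

*Step 1: descent to a finite-dimensional group.* Frobenius allows us to replace $t$ by $p^et$. By Corollary 2.4, we may then assume that $t$ is an integer and that $C^\bullet_{p^it}\to\bar C^\bullet_{p^it}$ is an isomorphism on cohomology through degree $s+1$, for all $i\ge0$. The Verschiebung filtration gives
$$H^s(W_\ell(C^\bullet)_t)\cong H^s(W_\ell(\bar C^\bullet)_t).$$

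The complex on the left involves only those $\xi_i$ with $2(p^i-1)\le p^{\ell-1}t$. These all satisfy $i<n$, where $n=\ell+t$. Let $\Gamma$ be the quotient of $G$ with coordinates $\xi_1,\dots,\xi_{n-1}$. The group above is then a summand of $H^s(W_\ell(\mathcal O(\Gamma^\bullet)))$.

*Step 2: the homology of the groups of points.* Let $R$ be a commutative $k$-algebra. Filter the abstract group $\Gamma(R)$ by the normal subgroups defined by $a_1=\dots=a_{2^i-1}=0$. This series has length at most $d=\lceil\log_2n\rceil$, and its quotients are elementary abelian $p$-groups.

The positive-degree integral homology of an elementary abelian $p$-group is killed by $p$. By induction with the Hochschild–Serre spectral sequence, $H_b(\Gamma(R);\mathbb Z)$ is killed by $p^{bd}$ for every $b\ge1$.

*Step 3: universal coefficients.* Work in the abelian category of functors from finitely generated commutative $k$-algebras to abelian groups. By Yoneda's lemma, $\mathbb Z[\Gamma^i]$ is projective and
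$$\operatorname{Hom}(\mathbb Z[\Gamma^i],W_\ell)=W_\ell(\mathcal O(\Gamma^i)).$$
The bar complex $\mathbb Z[\Gamma^\bullet]$ has homology functors $\mathcal H_b(R)=H_b(\Gamma(R);\mathbb Z)$. We obtain a spectral sequence
$$\operatorname{Ext}^a(\mathcal H_b,W_\ell)\Longrightarrow H^{a+b}(W_\ell(\mathcal O(\Gamma^\bullet))).$$
The functor $\mathcal H_0=\mathbb Z[\Gamma^0]$ is projective, so only the terms with $1\le b\le s$ contribute to degree $s$. By Step 2, the abutment in that degree is killed by $p^{s^2d}$. Since $d=\lceil\log_2(\ell+t)\rceil$, this is the required bound. ∎

There is a Bockstein exact sequence
$$0\to\mathbb H^s_t/p\to H^s_t\to\mathbb H^{s+1}_t[p]\to0,$$
whose first term is $Z^s_t$. Since $\mathbb H_t^{s+1}$ is finite, $\mathbb H_t^{s+1}[p]$ and $\mathbb H_t^{s+1}/p$ have the same dimension. This proves the equality in Theorem D(1). The inequality follows by summing, since $Z^0_t=0$.

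### 5.2. Constraints on cospherical classes

The reduction map $\mathbb W(\bar C^\bullet)\to\bar C^\bullet$ factors through $W(\bar C^\bullet)$. So a cospherical class in $H^s_t$ lies in $Z^s_t$.

For the Steenrod operations we use the Tate-valued Frobenius $\varphi:R\to R^{tC_p}$ of [NS, §IV.1]; compare [Y]. For a perfect $k$-algebra $R$, consider the two $\mathbb E_\infty$-maps
$$\mathbb W(R)\to R\xrightarrow{\ \varphi\ }R^{tC_p},\qquad \mathbb W(R)\to R\xrightarrow{\ z\mapsto z^p\ }R\xrightarrow{\ \rm can\ }R^{tC_p}.$$
They agree on $\pi_0$, so by (2) they are homotopic, naturally in $R$. Take $R=\bar C^\bullet$ and totalize. For a cospherical class $x$, we obtain $\varphi(x)=\mathrm{can}(\theta x)$ in
$$\pi_{-s}\operatorname{Tot}\big((\bar C^\bullet)^{tC_p}\big)=\prod_iH^{s+i}(\bar C^\bullet)\otimes\hat H^{-i}(C_p;k).$$

Now apply naturality of the Tate diagonal to $x:S^{-s}\to\operatorname{Tot}\bar C^\bullet$. It shows that $\varphi(x)$ is the total $p$-th power of $x$, multiplied by a homogeneous unit of $\hat H^*(C_p;k)$. Up to nonzero scalars, the algebraic Steenrod operations on $x$ are therefore components of $\varphi(x)$. But $\mathrm{can}(\theta x)$ has only the component $i=0$. So every operation that raises $s$ annihilates $x$.

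This proves part 2. The remaining assertions of Theorem D follow from parts 1 and 2 together with Theorem C(1). ∎
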